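\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{cite}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{booktabs}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\aff}{\operatorname{aff}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dvol}{d_{\mathrm{vol}}}
\newcommand{\dg}{d_{\gamma}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\yes}{\mathrm{yes}}
\newcommand{\no}{\mathrm{no}}

\begin{document}

\title{Hidden-Cone Lower Bounds for Convexity Testing in High Dimension}
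\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how many oracle calls are needed to tell a convex subset of $\R^n$ from a set that is $\eps$-far from every convex set. Our hard sets are bounded by quadrics whose directions of negative curvature form a randomly oriented cone. For sections and for one-sided testers, we adapt a hiding argument from noisy zeroth-order optimization and apply it to differences of queries. First, we disprove the conjecture of Rademacher and Vempala that random planar sections give a polynomial test. For every $\alpha\in(0,1)$ there is a set at relative distance $\Omega(\alpha^2)$ from convexity whose random sections of dimension up to about $(1-\alpha)n$ are convex with probability $1-3ne^{-\Omega(\alpha^2n)}$. Second, under the Gaussian measure, a non-adaptive one-sided tester needs $(1/\eps)^{\Omega(n)}$ queries. This matches the sample-based upper bound up to a factor $\log n$ in the exponent, and up to a constant factor in the exponent when $\eps\le n^{-\Omega(1)}$. Adaptive one-sided testers need $\Omega(n\log(1/\eps))$ calls, for both Gaussian measure and relative volume. Third, for every $\alpha>0$ there is a constant $\eps>0$ at which every Gaussian tester, including adaptive testers with two-sided error, needs $\Omega(n^{1-\alpha})$ queries. The previous bound for such testers was $\Omega(\log n)$.
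\end{abstract}

\begin{IEEEkeywords}
Adaptive lower bounds, convexity testing, hidden cone, membership oracle, property testing, random sections.
\end{IEEEkeywords}

\section{Introduction}
\IEEEPARstart{C}{onvexity} testing asks whether an unknown set $S\subset\R^n$ is convex, under the promise that otherwise it differs substantially from every convex set. Two versions are standard in high dimension. In the \emph{volume model} of Rademacher and Vempala \cite{RV}, distance is measured relative to the volume of $S$, and the tester receives both membership answers and uniform samples from $S$. In the \emph{Gaussian model} \cite{CFSS,CDNSW}, distance is Gaussian measure and the tester asks membership queries.

A nonconvex set always has a short witness: two points of $S$ and a point between them that is not in $S$. The difficulty is to find one. Rademacher and Vempala showed that lines through random points can miss all witnesses for an exponentially long time, and they conjectured that the two-dimensional version of this test has polynomial complexity. Much less has been excluded for arbitrary testers. In the Gaussian model the known lower bound for adaptive testers with two-sided error is $\Omega(\log n)$ \cite{CDNSW}. In the volume model the known negative results concern particular tests \cite{RV,BB}.

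Our starting point is the finite-budget hiding lemma of Pasechnyuk-Vilensky, Pavlov, Tak\'a\v{c}, and Gasnikov \cite{PPTG}. They place all useful information about a convex objective in a double cone around a random direction. They then run the algorithm on answers that do not depend on this direction and take a union bound over the resulting points. This does not apply directly to testing, because a set that is far from convex must be defective at many typical \emph{points}. What can be hidden is the \emph{direction} of the defect. We use sets for which every witness contains two points whose difference lies in a small cone, and we apply the union bound to differences.

\subsection{Contributions}
There are four groups of results, collected in Table~\ref{tab:summary}.
\begin{enumerate}
\item \emph{A hiding principle for differences.} Lemmas~\ref{lem:hiding} and \ref{lem:witness} reduce lower bounds for one-sided testers to the measure of one cone. The price of adaptivity is a factor of two for each answer that influences later queries.
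\item \emph{The planar-section conjecture is false.} Theorem~\ref{thm:sections} gives a set at constant distance from convexity whose random sections are convex with overwhelming probability, even when their dimension is $99\%$ of $n$.
\item \emph{One-sided testers.} Theorem~\ref{thm:gauss} gives the bounds $(1/\eps)^{\Omega(n)}$ without adaptivity and $\Omega(n\log(1/\eps))$ with adaptivity in the Gaussian model. The first bound settles the non-adaptive one-sided case of a question of Black, Blais, and Harms (Corollary~\ref{cor:match}). Theorem~\ref{thm:volume} gives the adaptive bound in the volume model.
\item \emph{Arbitrary testers.} Theorem~\ref{thm:two} gives $\Omega(n^{1-\alpha})$ queries at constant distance, and $\Omega(n/\log^4n)$ queries at distance $\Theta(1/\log^4n)$, for adaptive two-sided Gaussian testers.
\end{enumerate}

\subsection{Related Work}
Rademacher and Vempala \cite{RV} gave a tester with $(cn/\eps)^n$ samples in the volume model. Blais and Bommireddi \cite{BB} proved exponential lower bounds for the line segment test and for the convex hull test. Those two tests only examine convex combinations of the samples, whereas a section test examines their whole affine hull.

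In the Gaussian model, Chen, Freilich, Servedio, and Sun \cite{CFSS} studied testers that see only labeled Gaussian samples. With one-sided error, $(n/\eps)^{O(n)}$ samples suffice and $2^{\Omega(n)}$ are needed. With two-sided error, $n^{O(\sqrt n/\eps^2)}$ samples suffice, by way of the learning algorithm of \cite{KOS}. Black, Blais, and Harms \cite[Question~1.15]{BBH} asked whether queries improve on the sample-based bounds. The closest earlier work is that of Chen, De, Nadimpalli, Servedio, and Waingarten \cite{CDNSW}. At constant distance they proved the bound $n^{\Omega(1)}$ for adaptive one-sided testers and the bound $n^{1/4-c}$ for non-adaptive two-sided testers; the latter implies the $\Omega(\log n)$ bound quoted above. They also proved a bound for tolerant testing, which we do not consider. Convexity of functions is treated in \cite{BBB,PMMN}.

Several ingredients of our proofs come from elsewhere. The random cone and the union bound along transcripts that are independent of it are from \cite{PPTG}, which follows Li and Risteski \cite{LR}. We do not need the belt function or the Moreau envelope of \cite{PPTG}. Quadrics with matched moments and a constant fraction of negative coefficients appear in the non-adaptive bound of \cite{CDNSW}, which builds on \cite{CDST}. We replace them by orthogonally invariant random matrices. Removing adaptivity by rotational invariance is familiar from matrix query lower bounds \cite{SER,BHSW}, and corners of random matrices are compared in sketching lower bounds \cite{LNW}; see \cite{NSW} for testing positive semidefiniteness. Chebyshev moment matching and the $\chi^2$ expansion for Gaussian mixtures are standard in statistics \cite{WY}.

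\section{Model, Notation, and Testers}\label{sec:model}

We write $|\cdot|$ for the Euclidean norm, $P_W$ for the orthogonal projector onto a subspace $W$, and $\gamma$ for the standard Gaussian measure on $\R^n$. Input sets and the rules of all algorithms are Borel. An unmarked logarithm is natural.

\begin{definition}[Distance to convexity]
With the infima taken over convex sets $K\subset\R^n$, let
\[
\dg(S):=\inf_K\gamma(S\triangle K),\qquad
\dvol(S):=\inf_K\frac{\vol(S\triangle K)}{\vol(S)}.
\]
The second quantity is defined when $0<\vol(S)<\infty$. A set is \emph{$\eps$-far} if its distance in the model under discussion is at least $\eps$.
\end{definition}

\begin{definition}[Testers]
An \emph{$\eps$-tester} is a randomized algorithm that accepts each convex set and rejects each $\eps$-far set, in both cases with probability at least $2/3$. It is \emph{one-sided} if it accepts each convex set with probability one. Its \emph{cost} $T$ is the largest number of oracle calls it makes; in the volume model both membership queries and samples count.

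An algorithm that uses only membership queries is \emph{$b$-adaptive} if all of its query points are determined by its random seed and its first $b$ answers. Thus $b=0$ means non-adaptive, and every such algorithm of cost $T$ is $T$-adaptive.
\end{definition}

\begin{lemma}[Hiding of differences]\label{lem:hiding}
Let $q$ be a random quadratic form with $\Prob\{q(v)<0\}\le\delta$ for every fixed $v\in\R^n$, and let $S$ be a set determined by $q$. Run a $b$-adaptive algorithm with $T$ membership queries on $S$, with a seed independent of $q$. The probability that two of its queries $x,x'$ satisfy $q(x-x')<0$ is at most $2^{b-1}T^2\delta$.
\end{lemma}

\begin{lemma}[Witnesses meet the cone]\label{lem:witness}
Let $S=C\cap\{x:q(x)\le\tau\}$, where $C$ is convex and $q$ is a quadratic form.
\begin{itemize}
\item[(a)] If $Y\subset S$ is finite and $q(y-y')\ge0$ for all $y,y'\in Y$, then $\conv Y\subset S$.
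\item[(b)] If $q\ge0$ on a linear subspace $U$, then $S\cap(x+U)$ is convex for every $x$.
\item[(c)] Almost surely, a one-sided tester run on $S$ rejects only if two of its queries or samples $y,y'$ satisfy $q(y-y')<0$.
\end{itemize}
\end{lemma}

Both lemmas are proved in Appendix~\ref{app:hiding}.

\subsection{The Hard Family}
For a subspace $W$ of dimension $k$, $1\le k<n$, and for $0<\eta\le1$, put
\begin{equation}\label{eq:q}
q_W(x):=|P_{W^\perp}x|^2-\eta|P_Wx|^2 .
\end{equation}
The \emph{hidden cone} is $\{v:q_W(v)<0\}$. If $W$ is uniformly distributed, then Lemma~\ref{lem:cone} gives, for each fixed $v$,
\begin{equation}\label{eq:cone}
\Prob\{q_W(v)<0\}\le2^{k/2}(2\eta)^{(n-k)/2}.
\end{equation}

In the volume model we take $W=\R w$ for a unit vector $w$ and write $q_w$ for $q_W$. The hidden cone is then the double cone $\{v:|\ip wv|>(1+\eta)^{-1/2}|v|\}$, and the hard set is the truncated hyperboloid
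\begin{equation}\label{eq:Sw}
S_w:=\{x:\ |\ip wx|\le1,\ q_w(x)\le n-1\}.
\end{equation}
Lemma~\ref{lem:hyper} shows that $\dvol(S_w)\ge\eta/71$. In the Gaussian model we take $k=\lfloor n/2\rfloor$ and
\begin{equation}\label{eq:SW}
S_W:=\{x:q_W(x)\le\tau\}.
\end{equation}
Lemma~\ref{lem:SW} supplies a threshold $\tau=\tau(n,\eta)$ for which $\dg(S_W)\ge(\eta/600)^2$.

\section{Main Results}\label{sec:main}

\subsection{Outline of Results}
All four theorems rest on the same tension. A small amount of negative curvature creates many collinear triples that violate convexity, so the set is far from convex. The directions of these triples, however, are confined to a cone that the tester is unlikely to meet. Theorems~\ref{thm:sections}--\ref{thm:gauss} follow from this and Lemmas~\ref{lem:hiding} and \ref{lem:witness}. A two-sided tester need not exhibit a witness, so Theorem~\ref{thm:two} requires one more step. There we also conceal the \emph{existence} of the cone, by comparing the hard quadric with a random convex quadric that looks the same on every subspace the tester can reach.

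\subsection{Bounds in the Volume Model}

\begin{theorem}[Random sections]\label{thm:sections}
Let $n\ge3$ and $0<\alpha<1$. There is a compact set $S\subset\R^n$ with $\dvol(S)\ge\alpha^2/5000$ that has the following property. If $j+1\le(1-\alpha)(n-1)$ and $x_0,\ldots,x_j$ are independent uniform points of $S$, then
\[
\Prob\{S\cap\aff(x_0,\ldots,x_j)\text{ is not convex}\}\le3n\,e^{-\alpha^2(n-1)/32}.
\]
\end{theorem}

Take $j=2$ and $\alpha=1/2$. At the fixed distance $\eps=1/20000$, a test that inspects planes through three random points needs $e^{\Omega(n)}$ planes before it sees a nonconvex section. This holds even if it can decide the convexity of each section exactly and at no cost. The conjecture of \cite{RV} is therefore false.

\begin{theorem}[Hulls and one-sided testers]\label{thm:volume}
Let $n\ge3$ and $0<\eps<1/142$.
\begin{itemize}
\item[(a)] There is a compact set $S$ with $\dvol(S)\ge\eps$ that contains the convex hull of $N$ independent uniform points of $S$, except with probability at most
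\[
\frac{N^2}{2}\Bigl(\frac{284\,\eps}{n-1}\Bigr)^{(n-1)/2}.
\]
\item[(b)] Every one-sided $\eps$-tester in the volume model has cost
\[
T\ge\frac{n-1}{96}\log_2\frac1{142\,\eps}-1 .
\]
\end{itemize}
\end{theorem}

\subsection{Bounds in the Gaussian Model}
Below, $n_0$ is a sufficiently large absolute constant.

\begin{theorem}[One-sided testers]\label{thm:gauss}
Let $c_0=2400^{-2}$, $n\ge n_0$, and $0<\eps\le c_0$. Every $b$-adaptive one-sided $\eps$-tester of cost $T$ in the Gaussian model satisfies
\[
2^bT^2\ge(c_0/\eps)^{n/8}.
\]
Hence $T\ge(c_0/\eps)^{n/16}$ for non-adaptive one-sided testers, and $T\ge\frac n{16}\log_2(c_0/\eps)-1$ for all one-sided testers.
\end{theorem}

\begin{theorem}[Adaptive two-sided testers]\label{thm:two}
There is an absolute constant $c_1>0$ with the following property. Let $n\ge n_0$, let $p$ be an integer with $4\le p\le\log n$, and let $0<\eps\le c_1p^{-4}$. Every $\eps$-tester in the Gaussian model has cost
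\[
T\ge\frac{n^{1-2/p}}{80000\,p^4}.
\]
\end{theorem}

A fixed $p\ge2/\alpha$ gives $\Omega(n^{1-\alpha})$ at a constant distance. The choice $p=\lfloor\log n\rfloor$ gives $\Omega(n/\log^4n)$ at distance $c_1/\log^4n$. The theorem also improves the exponent $1/4$ of \cite{CDNSW} for non-adaptive testers.

\subsection{Summary of Proved Scales}
Table~\ref{tab:summary} places these bounds next to the earlier ones.

\begin{table}[ht]
\caption{Lower bounds for convexity testing. The earlier bounds are for constant $\eps$. The new bounds hold for sufficiently small $\eps$ and large $n$; in the last two rows $\eps$ is a constant depending on $\alpha$.}
\label{tab:summary}
\centering
\begin{tabular}{@{}lllll@{}}
\toprule
Model & Testers & Earlier bound & New bound & Theorem\\
\midrule
Volume & planar sections & conjectured polynomial \cite{RV} & $e^{\Omega(n)}$ & \ref{thm:sections}\\
Volume & convex hull test & exponential \cite{BB} & $(n/\eps)^{\Omega(n)}$ & \ref{thm:volume}(a)\\
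Volume & one-sided, adaptive & --- & $\Omega(n\log(1/\eps))$ & \ref{thm:volume}(b)\\
Gaussian & one-sided, non-adaptive & $n^{\Omega(1)}$ \cite{CDNSW} & $(1/\eps)^{\Omega(n)}$ & \ref{thm:gauss}\\
Gaussian & one-sided, adaptive & $n^{\Omega(1)}$ \cite{CDNSW} & $\Omega(n\log(1/\eps))$ & \ref{thm:gauss}\\
Gaussian & two-sided, non-adaptive & $n^{1/4-\alpha}$ \cite{CDNSW} & $\Omega(n^{1-\alpha})$ & \ref{thm:two}\\
Gaussian & two-sided, adaptive & $\Omega(\log n)$ \cite{CDNSW} & $\Omega(n^{1-\alpha})$ & \ref{thm:two}\\
\bottomrule
\end{tabular}
\end{table}

\section{Comparison With Achievable Query Complexities}\label{sec:compare}

By \cite[Thm.~2]{CFSS}, for every $\eps>0$ there is a one-sided $\eps$-tester in the Gaussian model that uses $(n/\eps)^{O(n)}$ labeled Gaussian samples. Such a tester is non-adaptive. Since $c_0/\eps\ge\eps^{-1/2}$ for $\eps\le c_0^2$, Theorem~\ref{thm:gauss} gives the following.

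\begin{corollary}[Matching bounds]\label{cor:match}
Let $Q(n,\eps)$ be the least cost of a non-adaptive one-sided $\eps$-tester in the Gaussian model. For $n\ge n_0$ and $0<\eps\le c_0^2$,
\[
\frac n{32}\log\frac1\eps\le\log Q(n,\eps)\le O\Bigl(n\log\frac n\eps\Bigr).
\]
In particular, $\log Q(n,\eps)=\Theta(n\log(n/\eps))$ whenever, in addition, $\eps\le n^{-c}$ for a fixed $c>0$.
\end{corollary}

For non-adaptive one-sided testers, the freedom to choose the query points thus improves the exponent by at most a factor $O(\log n)$ over random samples. This answers \cite[Question~1.15]{BBH} negatively for that class of testers, up to this factor. It also shows that one-sidedness is costly: at a small constant distance, non-adaptive testers need $2^{\Omega(n)}$ queries with one-sided error, while $n^{O(\sqrt n)}$ suffice with two-sided error \cite[Thm.~4]{CFSS}.

In the volume model, Theorem~\ref{thm:volume}(a) shows that a search for a witness inside the hull of the samples needs $(n/\eps)^{\Omega(n)}$ samples. Up to the constant in the exponent, this is the number used by the tester of \cite{RV}.

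\section{Extensions and Limits of the Method}\label{sec:ext}

\subsection{Other Ways of Choosing a Section}
Theorem~\ref{thm:sections} spans the section by samples. Choosing its orientation without looking at the set does no better, even if all translates are inspected.

\begin{proposition}\label{prop:flat}
Let $U$ be a fixed subspace of dimension $j$, $1\le j<n$, and let $w$ be a uniform unit vector. With probability at least $1-2^{j/2}(2\eta)^{(n-j)/2}$, every section $S_w\cap(x+U)$ is convex.
\end{proposition}

\begin{proof}
For $v\in U$ we have $\ip wv^2\le|P_Uw|^2|v|^2$, so
\[
q_w(v)=|v|^2-(1+\eta)\ip wv^2\ge|v|^2\bigl(|P_{U^\perp}w|^2-\eta|P_Uw|^2\bigr)=|v|^2q_U(w).
\]
By rotational invariance, \eqref{eq:cone} bounds the probability that $q_U(w)<0$. Now apply Lemma~\ref{lem:witness}(b).
\end{proof}

\subsection{Exact Values}
The hard sets of Theorem~\ref{thm:two} have the form $\{x:x^\top Ax\le\tau\}$. Lemma~\ref{lem:corner} allows each query to return the real number $x^\top Ax$. The theorem therefore remains valid for this stronger oracle, which locates the boundary exactly along any ray from the origin in a single call.

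\subsection{A Limit of the Union Bound}
The exponent $n\log(1/\eps)$ cannot be improved by a sharper analysis of the cone of \eqref{eq:q}.

\begin{proposition}\label{prop:net}
There is a fixed set of at most $(1+6/\sqrt\eta)^n$ vectors that meets the hidden cone of $q_W$ for every $W$.
\end{proposition}

\begin{proof}
The usual volume argument gives a $(\sqrt\eta/3)$-net of the unit sphere of this size. Let $v$ be a net point within $\sqrt\eta/3$ of a unit vector of $W$. Then $|P_{W^\perp}v|^2\le\eta/9$ and $|P_Wv|^2\ge4/9$, so $q_W(v)<0$.
\end{proof}

A superlinear adaptive bound at constant distance would thus need a different family, or would have to use more about a membership answer than the fact that it is one bit.

\section{Discussion}\label{sec:discussion}

Two questions are settled here. Random sections do not give a polynomial convexity test, and non-adaptive one-sided testing in Gaussian space has complexity $2^{\widetilde\Theta(n)}$ at small constant distance. For unrestricted Gaussian testers, the lower bound rises from logarithmic to almost linear.

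We have not determined the complexity of adaptive testing, and we prove no new upper bound. A factor $\log n$ remains in the exponent of Corollary~\ref{cor:match} when $\eps$ is constant. In Theorem~\ref{thm:two}, the distance decreases as the exponent approaches one, and we do not know whether a single constant distance forces $\Omega(n)$ queries. That theorem is also confined to the Gaussian model. Finally, the constants have not been optimized, and the admissible values of $\eps$ are very small.

\section*{Guide to the Appendices}
Appendix~\ref{app:hiding} contains the cone estimate and the two lemmas of Section~\ref{sec:model}. Appendix~\ref{app:volume} treats the volume model. Appendix~\ref{app:gauss} bounds the Gaussian distance of a quadric from convexity and proves Theorem~\ref{thm:gauss}. Appendix~\ref{app:two} proves Theorem~\ref{thm:two}.

We use three standard facts.
\begin{itemize}
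\item[(F1)] Let $\Gamma$ be an $N\times M$ standard Gaussian matrix, $M\le N$, and let $s\ge0$. Each of the events $\sigma_{\min}(\Gamma)<\sqrt N-\sqrt M-s$ and $\sigma_{\max}(\Gamma)>\sqrt N+\sqrt M+s$ has probability at most $e^{-s^2/2}$ \cite[Thm.~II.13]{DS}. A standard Gaussian vector $g\in\R^N$ satisfies $\Prob\{|g|>\sqrt N+s\}\le e^{-s^2/2}$.
\item[(F2)] Let $\Xi$ be a symmetric $n\times n$ matrix with independent centered Gaussian entries on and above the diagonal, of variance $2/n$ on the diagonal and $1/n$ above it. Its law is invariant under orthogonal conjugation, and $\|\Xi\|_{\mathrm{op}}\le3$ with probability tending to one \cite[Thm.~II.11]{DS}.
\item[(F3)] For independent centered random variables $\zeta_i$ of total variance $v$, the distribution function of $v^{-1/2}\sum_i\zeta_i$ differs from the standard normal one by at most $6v^{-3/2}\sum_i\E|\zeta_i|^3$ \cite[Sec.~XVI.5]{Feller}.
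\end{itemize}

\appendices

\section{Hiding Lemma and Witnesses}\label{app:hiding}

\begin{lemma}[Measure of the cone]\label{lem:cone}
Inequality \eqref{eq:cone} holds for every $v\in\R^n$.
\end{lemma}

\begin{proof}
The case $v=0$ is trivial. Otherwise, by rotational invariance, we may fix $W$ and replace $v$ by a standard Gaussian vector. The event becomes $\chi^2_{n-k}<\eta\chi^2_k$ with independent chi-squared variables. By Markov's inequality its probability is at most
\[
\E\exp\Bigl(\frac{\chi^2_k}4-\frac{\chi^2_{n-k}}{4\eta}\Bigr)=2^{k/2}\Bigl(1+\frac1{2\eta}\Bigr)^{-(n-k)/2}\le2^{k/2}(2\eta)^{(n-k)/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:hiding}]
Condition on the seed. For each string $z\in\{0,1\}^b$, let $X(z)$ be the list of queries that the algorithm makes when its first $b$ answers are $z$. These $2^b$ lists do not depend on $q$, and the actual list of queries is one of them. Together they contain at most $2^bT^2/2$ unordered pairs of points from a common list. Each pair satisfies $q(x-x')<0$ with probability at most $\delta$. Take a union bound and average over the seed.
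\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:witness}]
(a) For weights $\lambda_i\ge0$ with sum one, expanding the quadratic form gives
\[
q\Bigl(\sum_i\lambda_iy_i\Bigr)=\sum_i\lambda_iq(y_i)-\frac12\sum_{i,i'}\lambda_i\lambda_{i'}\,q(y_i-y_{i'})\le\tau .
\]
The point $\sum_i\lambda_iy_i$ also lies in the convex set $C$.

(b) Apply (a) to any two points of the section.

(c) Call a run on $S$ \emph{consistent} with a convex set $K$ if all its membership answers agree with $K$ and all its samples lie in $K$. Fix a full-dimensional polytope $K$. In the Gaussian model, a seed that gives a consistent rejecting run on $S$ also gives a rejecting run on $K$, so such seeds have probability zero. In the volume model, consider the runs that use exactly $i$ samples. The law of $i$ uniform points of $S$, restricted to $K^i$, is absolutely continuous with respect to the law of $i$ uniform points of $K$. Hence consistent rejecting runs again have probability zero. By countability, almost surely no rejecting run is consistent with a full-dimensional polytope that has rational vertices.

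Now consider a run in which no two queries or samples satisfy $q(y-y')<0$. Let $Y$ consist of its samples and its positively answered queries. By (a), the compact set $\conv Y$ contains none of the finitely many negatively answered queries. Some full-dimensional rational polytope therefore contains $Y$ and avoids all of these queries. The run is consistent with this polytope, so almost surely it does not reject.
\end{proof}

\section{The Volume Model}\label{app:volume}

Put $m=n-1\ge2$ and write $x=y+tw$ with $y\perp w$. Then
\[
S_w=\{(y,t):|t|\le1,\ |y|^2\le m+\eta t^2\}.
\]
Let $V$ be the volume of the $m$-dimensional ball of radius $\sqrt m$. The ball $\{y:|y|^2\le m+u\}$ has volume $Vh(u)$, where $h(u):=(1+u/m)^{m/2}$. We have $h(u)\le e^{u/2}$ for $u\ge-m$, and $h'(u)\ge1/2$ for $u\ge0$.

\begin{lemma}[The hyperboloid]\label{lem:hyper}
For $0<\eta\le1$, we have $\dvol(S_w)\ge\eta/71$. Moreover, $S_w$ lies in the centered ball $B$ of radius $\sqrt{n+1}$, and $\vol(S_w)\ge\vol(B)/4$.
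\end{lemma}

\begin{proof}
The bounds on $h$ give $2V\le\vol(S_w)\le2e^{1/2}V<3.3V$. Let
\[
\cG:=\Bigl\{(y,t):|t|\le\tfrac18,\ m+\tfrac{\eta}{64}<|y|^2\le m+\tfrac{25\eta}{64}\Bigr\}.
\]
If $x\in\cG$, then $x\notin S_w$. The points $x\pm\frac34w$ lie in $S_w$, because their $t$-coordinates have modulus in $[\frac58,\frac78]$. For every convex $K$, at least one of these three points belongs to $S_w\triangle K$. The sets $\cG$, $\cG+\frac34w$, and $\cG-\frac34w$ are disjoint, so
\[
\vol(S_w\triangle K)\ge\vol(\cG)=\frac V4\Bigl(h\bigl(\tfrac{25\eta}{64}\bigr)-h\bigl(\tfrac{\eta}{64}\bigr)\Bigr)\ge\frac{3\eta V}{64}.
\]
Dividing by $3.3V$ proves the first claim. Every point of $S_w$ has $|x|^2\le m+2=n+1$. Finally,
\[
\vol(B)=V\int_{t^2\le m+2}h(2-t^2)\,dt\le Ve\sqrt{2\pi}<7V.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sections}]
Take $S=S_w$ with any $w$ and $\eta=\alpha^2/64$. Lemma~\ref{lem:hyper} gives $\dvol(S)\ge\alpha^2/4544$.

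Write $x_i=(y_i,t_i)$. Given $t_i$, the point $y_i$ is uniform in a centered ball of radius at least $\sqrt m$. We may therefore write $y_i=\rho_ig_i/|g_i|$, where $\rho_i=|y_i|$ and the $g_i\in\R^m$ are independent standard Gaussian vectors, independent of all $(\rho_i,t_i)$. We have
\[
\Prob\{\rho_i<\tfrac34\sqrt m\}\le(\tfrac34)^m\le e^{-m/8},\qquad
\Prob\{|g_i|>\tfrac32\sqrt m\}\le e^{-m/8}.
\]
Let $\Gamma$ be the matrix with columns $g_0,\ldots,g_j$. Since $\sqrt m-\sqrt{j+1}\ge\alpha\sqrt m/2$, fact (F1) gives $\sigma_{\min}(\Gamma)\ge\alpha\sqrt m/4$ except with probability $e^{-\alpha^2m/32}$.

Outside an event of probability at most $3ne^{-\alpha^2m/32}$, this singular value bound holds and all ratios $\rho_i/|g_i|$ are at least $1/2$. Then, for every $a\in\R^{j+1}$,
\[
q_w\Bigl(\sum_ia_ix_i\Bigr)=\Bigl|\sum_ia_iy_i\Bigr|^2-\eta\Bigl(\sum_ia_it_i\Bigr)^2\ge\Bigl(\frac{\alpha^2m}{64}-\eta(j+1)\Bigr)|a|^2\ge0 .
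\]
Thus $q_w\ge0$ on the direction space of $\aff(x_0,\ldots,x_j)$, and Lemma~\ref{lem:witness}(b) applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:volume}]
Take $\eta=71\eps$, so that every $S_w$ is $\eps$-far.

(a) If two samples satisfy $q_w(x_i-x_{i'})<0$, then $|y_i-y_{i'}|^2<4\eta$. Given $x_i$ and $t_{i'}$, this has probability at most $(4\eta/m)^{m/2}$. Take a union bound over the pairs and apply Lemma~\ref{lem:witness}(a).

(b) Let $w$ be uniform, and run the tester on $S_w$. Simulate each of its samples by querying independent uniform points of $B$ until one lies in $S_w$. The ball $B$ does not depend on $w$, so these points can be included in the seed. By Lemma~\ref{lem:hyper}, the simulation makes at most $4T$ membership queries in expectation. It therefore makes at most $T':=24T$ queries with probability at least $5/6$. Stop it after $T'$ queries.

The tester rejects with probability at least $2/3$. By Lemma~\ref{lem:witness}(c), the stopped simulation queries two points with $q_w(x-x')<0$ with probability at least $1/2$. Apply Lemma~\ref{lem:hiding} with $b=T'$ and with $\delta=\sqrt2\,(142\eps)^{m/2}$ from \eqref{eq:cone}. Since $T'^2\le2^{T'+1}$,
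\[
\tfrac12\le2^{T'-1}T'^2\delta\le4^{24T}\delta .
\]
Taking logarithms gives $48T\ge\frac m2\log_2\frac1{142\eps}-\frac32$, which implies the claim.
\end{proof}

\section{Gaussian Distance and One-Sided Testers}\label{app:gauss}

The next lemma serves both Gaussian theorems. A random step inside the negative subspace lowers the quadratic form in both directions, while changing the Gaussian law only slightly.

\begin{lemma}[Distance of a quadric]\label{lem:far}
Let $A$ be symmetric, $q(x)=x^\top Ax$, and $S=\{q\le\tau\}$. Suppose that $q(v)\le-a|v|^2$ on a subspace $W$ of dimension $k\ge32$, where $a>0$. Put
\[
\cG:=\Bigl\{x:\ \tau<q(x)\le\tau+\frac{a\sqrt k}4,\quad|P_WAx|^2\le\frac{a^2k^{3/2}}{256}\Bigr\}.
\]
Then $\dg(S)\ge\gamma(\cG)^2/64$.
\end{lemma}

\begin{proof}
Let $X\sim\gamma$ and $Z\sim\mathcal N(0,k^{-1/2}P_W)$ be independent. By Chebyshev's inequality, $|Z|^2\ge\sqrt k/2$ except with probability $8/k\le1/4$, and in that case $q(Z)\le-a\sqrt k/2$. For $x\in\cG$, the centered variable $2\ip{Ax}Z$ has variance at most $a^2k/64$. Its modulus is thus at most $a\sqrt k/4$ except with probability $1/4$. When both bounds hold,
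\[
q(x\pm Z)=q(x)\pm2\ip{Ax}Z+q(Z)\le\tau .
\]
Hence, with probability at least $\gamma(\cG)/2$, we have $X\notin S$ while $X+Z$ and $X-Z$ lie in $S$.

Let $K$ be convex and $D=S\triangle K$. On the event just described, one of $X$, $X+Z$, $X-Z$ lies in $D$. The points $X\pm Z$ have the common law $\nu=\mathcal N(0,I+k^{-1/2}P_W)$. In one dimension, the density of $\mathcal N(0,1+s)$ with respect to $\mathcal N(0,1)$ has second moment $(1-s^2)^{-1/2}$. Therefore
\[
\int\Bigl(\frac{d\nu}{d\gamma}\Bigr)^2d\gamma=(1-1/k)^{-k/2}\le2,
\]
and $\nu(D)\le\sqrt{2\gamma(D)}$ by the Cauchy--Schwarz inequality. We conclude that
\[
\gamma(\cG)/2\le\gamma(D)+2\sqrt{2\gamma(D)}\le4\sqrt{\gamma(D)}.\qedhere
\]
\end{proof}

\begin{lemma}[Choice of the threshold]\label{lem:SW}
Let $n\ge n_0$, $k=\lfloor n/2\rfloor$, and $0<\eta\le1$. There is a number $\tau=\tau(n,\eta)$ such that $\dg(S_W)\ge(\eta/600)^2$ for every $W$ of dimension $k$.
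\end{lemma}

\begin{proof}
By rotational invariance it suffices to treat one $W$. Use Lemma~\ref{lem:far} with $A=P_{W^\perp}-\eta P_W$ and $a=\eta$. The second condition in $\cG$ reads $|P_Wx|^2\le k^{3/2}/256$. By Markov's inequality it fails on a set of Gaussian measure at most $256/\sqrt k$.

For $X\sim\gamma$, the variable $q_W(X)$ has mean $\tr A$ and variance at most $2n$. So $|q_W(X)-\tr A|<3\sqrt n$ except with probability $2/9$. For $n\ge n_0$, both conditions hold on a set of measure at least $1/2$. Since $n/k\le9/4$, the interval $(\tr A-3\sqrt n,\tr A+3\sqrt n)$ is covered by at most $37/\eta$ intervals of the form $(\tau,\tau+\eta\sqrt k/4]$. One of these values of $\tau$ gives $\gamma(\cG)\ge\eta/74$, and $8\cdot74<600$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gauss}]
Take $\eta=600\sqrt\eps\le1/4$ and $k=\lfloor n/2\rfloor$, and let $W$ be uniform. By Lemma~\ref{lem:SW}, $S_W$ is always $\eps$-far. Since $k\le n-k$ and $4\eta\le1$, inequality \eqref{eq:cone} gives
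\[
\Prob\{q_W(v)<0\}\le(4\eta)^{(n-k)/2}\le(4\eta)^{n/4}=(\eps/c_0)^{n/8}.
\]
The tester rejects with probability at least $2/3$. Lemmas~\ref{lem:witness}(c) and \ref{lem:hiding} then give
\[
\tfrac23\le2^{b-1}T^2(\eps/c_0)^{n/8}.
\]
The two special cases are $b=0$ and $b=T$; in the second we use $T^2\le2^{T+1}$.
\end{proof}

\section{Adaptive Two-Sided Testers}\label{app:two}

Throughout, $4\le p\le\log n$, and
\[
\eta:=p^{-2},\qquad\sigma:=\eta/100,\qquad r:=\lfloor n/10\rfloor .
\]
Constants and $o(1)$ terms do not depend on $p$. The \emph{$T$-corner} of a matrix is its leading $T\times T$ principal submatrix.

\begin{lemma}[Matched moments]\label{lem:moments}
There are finitely supported probability measures $\nu_\yes$ on $[0,1]$ and $\nu_\no$ on $\{-\eta\}\cup[0,1]$ whose moments agree up to order $p$, and such that $\nu_\no(\{-\eta\})\ge1/5$ and $\nu_\no(\{1\})\ge1/2$.
\end{lemma}

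\begin{proof}
Let $s_j=(1-\cos(j\pi/p))/2$ for $j=0,\ldots,p$, and let $L_j=\prod_{i\ne j}\frac{-\eta-s_i}{s_j-s_i}$. The sign of $L_j$ is $(-1)^j$. By Lagrange interpolation, every polynomial $P$ of degree at most $p$ satisfies
\begin{equation}\label{eq:lagrange}
P(-\eta)=\sum_jL_jP(s_j).
\end{equation}
The choice $P=1$ gives $\sum_jL_j=1$. Next take $P(s)=C_p(1-2s)$, where $C_p$ is the Chebyshev polynomial, so that $P(s_j)=(-1)^j$. Since $1+2\eta\le\cosh(2\sqrt\eta)$,
\[
\sum_j|L_j|=C_p(1+2\eta)\le\cosh(2p\sqrt\eta)=\cosh2<4 .
\]
Hence $\Lambda:=\sum_{j\text{ even}}L_j=1+\sum_{j\text{ odd}}|L_j|<5/2$. With $\delta_s$ denoting the point mass at $s$, define
\[
\nu_\yes:=\frac{\delta_1}2+\frac1{2\Lambda}\sum_{j\text{ even}}L_j\delta_{s_j},\qquad
\nu_\no:=\frac{\delta_1}2+\frac1{2\Lambda}\Bigl(\delta_{-\eta}+\sum_{j\text{ odd}}|L_j|\delta_{s_j}\Bigr).
\]
Their moments agree by \eqref{eq:lagrange}.
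\end{proof}

For $\nu\in\{\nu_\yes,\nu_\no\}$ consider the random matrix and the random set
\begin{equation}\label{eq:ensemble}
A:=3\sigma I+\sigma\Xi+\frac1n\sum_{l=1}^r\lambda_lg_lg_l^\top,\qquad S_A:=\{x:x^\top Ax\le\tau\}.
\end{equation}
Here $\Xi$ is as in (F2), $\lambda_l\sim\nu$, and $g_l\sim\gamma$, all independent. We take $\tau:=\E\tr A$. This number is the same for both choices of $\nu$, because their first moments agree. Both laws of $A$ are invariant under orthogonal conjugation.

\begin{lemma}[The two ensembles]\label{lem:ensembles}
Let $n\ge n_0$. For $\nu=\nu_\yes$, the set $S_A$ is convex with probability at least $0.95$. For $\nu=\nu_\no$, we have $\dg(S_A)\ge c_1p^{-4}$ with probability at least $0.95$, where $c_1>0$ is absolute.
\end{lemma}

\begin{proof}
By (F2), $0\preceq3\sigma I+\sigma\Xi\preceq6\sigma I$ with probability $1-o(1)$. For $\nu_\yes$ this gives $A\succeq0$, which proves the first claim. From now on let $\nu=\nu_\no$.

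\emph{Step 1: a typical event.} Let $\Gamma$ be the $n\times r$ matrix with columns $g_l$. Put $I_-=\{l:\lambda_l=-\eta\}$ and $I_+=\{l:\lambda_l=1\}$. By (F1) and Chebyshev's inequality, with probability $1-o(1)$ the bound on $\Xi$ holds and
\[
\tfrac12\sqrt n\le\sigma_{\min}(\Gamma)\le\sigma_{\max}(\Gamma)\le\sqrt{2n},\qquad|I_-|\ge r/6,\qquad|I_+|\ge r/3 .
\]
The variance of $\tr A$ is at most $2\sigma^2+r(1+2/n)\le n$. So $|\tr A-\tau|\le10\sqrt n$ with probability at least $0.99$. Fix an outcome with all these properties. In particular $\|A\|_{\mathrm{op}}\le6\sigma+2\le3$.

\emph{Step 2: two subspaces.} Let $W_\pm$ consist of the vectors $v=\Gamma(\Gamma^\top\Gamma)^{-1}u$ with $u\in\R^r$ supported on $I_\pm$. Then $\dim W_\pm=|I_\pm|$. Such a vector satisfies $\ip{g_l}v=u_l$ for all $l$, and $|v|^2\le4|u|^2/n$. Consequently,
\[
v^\top Av\le\Bigl(6\sigma-\frac\eta4\Bigr)|v|^2\le-\frac\eta6|v|^2\quad\text{on }W_-,\qquad
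v^\top Av\ge\frac14|v|^2\quad\text{on }W_+ .
\]
By the second inequality, at least $r/3$ eigenvalues of $A$ are at least $1/4$. Thus $r/48\le\|A\|_F^2\le9n$.

\emph{Step 3: the window.} Apply Lemma~\ref{lem:far} with $W=W_-$, $k=|I_-|$, and $a=\eta/6$. For $X\sim\gamma$, the variable $X^\top AX-\tr A$ is a sum of independent terms $\mu_i(\xi_i^2-1)$, where the $\mu_i$ are the eigenvalues of $A$ and the $\xi_i$ are standard Gaussian. Its variance is $2\|A\|_F^2=\Theta(n)$, and $|\mu_i|\le3$. The error in (F3) is therefore $O(n^{-1/2})$.

After standardization, the interval $(\tau,\tau+a\sqrt k/4]$ lies within an absolute constant of the origin and has length $\Omega(\eta)$. Hence $X^\top AX$ falls in it with probability at least $c\eta-O(n^{-1/2})$, for an absolute $c>0$. Also $|X|^2\le2n$ except with probability $2/n$. In that case
\[
|P_WAX|^2\le18n\le a^2k^{3/2}/256,
\]
because $\eta\ge(\log n)^{-2}$, $k\ge r/6$, and $n\ge n_0$. It follows that $\gamma(\cG)\ge c\eta/2$, and Lemma~\ref{lem:far} gives $\dg(S_A)\ge c^2\eta^2/256$.
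\end{proof}

An answer $x^\top Ax$ carries no information about the component of $Ax$ orthogonal to the queries made so far. The next lemma uses this to remove adaptivity.

\begin{lemma}[Reduction to a corner]\label{lem:corner}
Consider a deterministic adaptive algorithm that makes $T\le n$ queries and receives the values $x^\top Ax$. There is a Borel map $\Phi$ on symmetric $T\times T$ matrices with the following property. Whenever the law of $A$ is invariant under orthogonal conjugation, the transcript has the same law as $\Phi(M)$, where $M$ is the $T$-corner of $A$.
\end{lemma}

\begin{proof}
We construct orthogonal matrices $U_0=I,U_1,\ldots,U_T$ by induction. Write $A_j=U_j^\top AU_j$, and let $M_j$ be its $j$-corner. We maintain two properties:
\begin{itemize}
\item[(i)] $A_j$ has the same law as $A$;
\item[(ii)] $U_j$ and the first $j$ queries and answers are Borel functions of $M_j$, and these functions do not depend on the law of $A$.
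\end{itemize}
Both are trivial for $j=0$.

By (ii), the next query $x_{j+1}$ is a function of $M_j$. Let $\mathcal H_j$ be the group of orthogonal matrices that fix $e_1,\ldots,e_j$. Choose $O=O(M_j)\in\mathcal H_j$ in a Borel way, for example by a reflection, so that $O^\top U_j^\top x_{j+1}$ lies in the span of $e_1,\ldots,e_{j+1}$. Put $U_{j+1}=U_jO$.

Conjugation by an element of $\mathcal H_j$ does not change the $j$-corner. So $M_j$ is the $j$-corner of $M_{j+1}$, and $U_{j+1}$ is a function of $M_{j+1}$. The new answer equals $z^\top A_{j+1}z$, where $z=U_{j+1}^\top x_{j+1}$ is supported on the first $j+1$ coordinates. It is therefore a function of $M_{j+1}$ as well, which proves (ii).

For (i), let $H$ be Haar distributed on $\mathcal H_j$ and independent of $A$. The matrix $H^\top A_jH$ has the same law as $A_j$ and has $j$-corner $M_j$. Hence $A_{j+1}$ has the same law as $(HO)^\top A_j(HO)$. Given $A_j$, the matrix $HO$ is again Haar distributed. So this is the law of $H^\top A_jH$, which is the law of $A$.

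Properties (i) and (ii) for $j=T$ prove the lemma.
\end{proof}

\begin{lemma}[The corners are close]\label{lem:tv}
Let $n\ge n_0$ and $T=\lfloor n^{1-2/p}/(80000p^4)\rfloor$. The laws of the $T$-corner of \eqref{eq:ensemble} under $\nu_\yes$ and $\nu_\no$ are at total variation distance at most $0.01$.
\end{lemma}

\begin{proof}
Equip the symmetric $T\times T$ matrices with the Frobenius inner product, and let $\varphi$ be the standard Gaussian measure on this space. The $T$-corner of $\sigma\Xi$ is $\sigma\sqrt{2/n}\,\xi$ with $\xi\sim\varphi$.

Change the law of one coefficient $\lambda_l$ at a time. In each of these $r$ steps, the other terms of \eqref{eq:ensemble} form a common independent summand, which cannot increase total variation. After rescaling, it suffices to compare the two laws of
\[
\xi+u(\lambda,g),\qquad u(\lambda,g):=\frac{\lambda gg^\top}{\sigma\sqrt{2n}},
\]
where $g\in\R^T$ is standard Gaussian and $\lambda$ has law $\nu_\yes$ or $\nu_\no$. Let $\Delta$ be their total variation distance.

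Let $\kappa$ be the law of $g$ restricted to $\{|g|^2\le2T\}$, without renormalization. By the Chernoff bound, the omitted mass is at most $(2/e)^{T/2}\le e^{-T/8}$. On the retained part, the difference of the two laws has the following density with respect to $\varphi$:
\[
D(\xi)=\iint e^{\ip\xi u-\|u\|_F^2/2}\,d(\nu_\yes-\nu_\no)(\lambda)\,d\kappa(g),\qquad u=u(\lambda,g).
\]
Thus $\Delta\le\frac12\|D\|_{L^2(\varphi)}+e^{-T/8}$.

For two shifts $u=u(\lambda,g)$ and $u'=u(\lambda',g')$,
\[
\int e^{\ip\xi u-\|u\|_F^2/2}\,e^{\ip\xi{u'}-\|u'\|_F^2/2}\,d\varphi(\xi)=e^{\ip u{u'}},\qquad
\ip u{u'}=\frac{\lambda\lambda'\ip g{g'}^2}{2\sigma^2n}.
\]
Put $\beta_j=\int\lambda^j\,d(\nu_\yes-\nu_\no)$. Then $\beta_j=0$ for $j\le p$, and $|\beta_j|\le2$ for all $j$. Since $\ip u{u'}$ is bounded on the domain of integration, we may expand the exponential:
\[
\|D\|_{L^2(\varphi)}^2=\sum_{j>p}\frac{\beta_j^2}{j!\,(2\sigma^2n)^j}\iint\ip g{g'}^{2j}\,d\kappa(g)\,d\kappa(g').
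\]
For $|g|^2\le2T$, dropping the restriction on $g'$ bounds the integral over $g'$ by $(2T)^j(2j-1)!!\le(4T)^jj!$. Put $\rho:=2T/(\sigma^2n)$. The choice of $T$ gives $\rho\le\frac14n^{-2/p}$, and so
\[
\|D\|_{L^2(\varphi)}^2\le4\sum_{j>p}\rho^j\le8\rho^{p+1}.
\]
Since $p\ge4$,
\[
\Delta\le\sqrt2\,\rho^{(p+1)/2}+e^{-T/8}\le\frac{\sqrt2}{32n}+e^{-T/8}.
\]
Finally, $T\ge\sqrt n/(80000\log^4n)-1$, so $re^{-T/8}=o(1)$. The distance between the two corners is at most $r\Delta\le\sqrt2/320+o(1)\le0.01$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Suppose that an $\eps$-tester has cost at most the integer $T$ of Lemma~\ref{lem:tv}. Run it on the set $S_A$ of \eqref{eq:ensemble}. By Lemma~\ref{lem:ensembles}, it accepts with probability at least $0.95\cdot\frac23>0.63$ under $\nu_\yes$, and with probability at most $\frac13+0.05<0.39$ under $\nu_\no$.

Each membership answer is determined by $x^\top Ax$ and the common threshold $\tau$. For each fixed seed, Lemmas~\ref{lem:corner} and \ref{lem:tv} therefore show that the two acceptance probabilities differ by at most $0.01$. The same holds after averaging over the seed, which is a contradiction. Hence the cost is at least $T+1>n^{1-2/p}/(80000p^4)$.
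\end{proof}

\end{document}
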